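\documentclass[11pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EXP}{\mathbb{E}}
\newcommand{\PROB}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\hit}{hit}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\diam}{diam}

\title{Exceptional rotations for every property: an entropy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a process of Erd\H{o}s--R\'enyi graphs indexed by a set of unit
vectors. How rich must the index set be for some graph of the process to
have a given rare property? We answer this question for all properties at
once. More generally, we give a criterion for $N$ independent copies of a
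unit-variance Gaussian process to hit an arbitrary Borel subset of $\R^N$.
The process enters the criterion only through its metric entropy. The
criterion is necessary for every process. For stationary processes it is
also sufficient, up to a constant factor in the entropy that depends neither
on $N$ nor on the target. This extends the Dudley--Fernique theorem from
half-spaces to all sets. We deduce a comparison theorem for arbitrary
events, and determine, up to universal constants, the VC dimension at which
any given graph property first appears.
\end{abstract}

\section{Introduction}

How large must a family of random objects be before one of its members
behaves atypically? For linear statistics the answer is classical. Uniform
deviations of empirical means are controlled by the dimension of Vapnik and
Chervonenkis \cite{VC}. The theorems of Dudley \cite{Dud} and Fernique
\cite{Fer} determine the supremum of a stationary Gaussian process, up to a
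universal factor, from the metric entropy of its index set.

Addario-Berry, Bhamidi, Bubeck, Devroye, Lugosi, and Oliveira \cite{AB}
called for a similar theory for complex random structures. In their model,
each pair $e$ of vertices from $\{1,\ldots,n\}$ receives an independent
standard normal vector $g_e\in\R^d$. A unit vector $t$ defines the graph
with edge set $\{e:\inner{g_e}{t}\ge\Phi^{-1}(1-p)\}$, where $\Phi$ is the
normal distribution function. Each of these graphs has law $G(n,p)$, and a
direction whose graph is atypical is called an \emph{exceptional rotation}.
They bounded the dimension at which exceptional rotations appear for the
clique number, the chromatic number, and connectivity. They also asked how,
in general, the geometry of the class of sets defining the graphs determines
which properties appear.

We answer this question for homogeneous classes of half-spaces and for every
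property. The graph structure plays no role, so we use the following
setting. An \emph{index set} $T$ is a nonempty compact set of unit vectors
in a Hilbert space. Let $X_t\in\R^N$ have independent coordinates, each a
centered Gaussian process with covariance $\inner{s}{t}$. For a Borel set
$A\subset\R^N$, put
\[
 \hit(T,A)=\sup_{F\subset T\text{ finite}}
 \PROB\{X_t\in A\text{ for some }t\in F\}~.
\]
In the graph model $N=\binom n2$ and $X_t=(\inner{g_e}{t})_e$, and $A$ is
the set of vectors whose graph has the property in question. When
$T=S^{d-1}$, the restriction to finite sets changes nothing: by
transversality, almost surely each graph that occurs does so on an open set
of directions.

Our estimates hold up to a constant factor in the richness of $T$. To
express this, let
\[
 T^{(k)}=\{k^{-1/2}(t_1,\ldots,t_k):t_1,\ldots,t_k\in T\}~.
\]
This is the index set of the normalized sum of $k$ independent copies of the
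process. Passing to $T^{(k)}$ multiplies the expected supremum of a linear
statistic by $\sqrt k$. If $T\subset S^{d-1}$, then
$T^{(k)}\subset S^{kd-1}$.

We define a number $\hull_\lambda(T,A)$, the Gaussian measure of an explicit
enlargement of $A$, which depends on $T$ only through its entropy numbers.
The main result, Theorem \ref{thm:entropy}, states that
\[
 \hit(T,A)-4e^{-\lambda/8}\ \le\ \hull_\lambda(T,A)\ \le\
 \hit(T^{(k)},A)+e^{-\lambda}\qquad(\lambda\ge16,\ k\ge C\lambda)~.
\]
The first inequality holds for every $T$. The second holds for homogeneous
$T$, in particular for all stationary processes, for which $C$ is universal.
No monotonicity, convexity, smoothness, or symmetry is required of $A$, and
nothing depends on $N$. In the graph model the constants are thus uniform in
$n$, in $p$, and in the property.

Two consequences stand out. First, an event that can be produced by some
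process can also be produced by a bounded number of copies of any stationary
process with at least as much entropy. Second, each property has an explicit
threshold $\kappa$. No class of half-spaces of VC dimension below $\kappa/C$
is likely to produce the property, in any ambient dimension, while the full
sphere does so in every dimension above $C\kappa$.

Earlier work covers special targets or special processes. The
Dudley--Fernique theorem and Talagrand's majorizing measure theorem
\cite{Tal} correspond to half-spaces $A$, and recent developments such as
\cite{vH,Zad} also concern linear suprema. Estimates of hitting
probabilities by capacities and Hausdorff measures \cite{BLX,NV,HV} allow
general targets and give exact exponents. However, they concern a fixed $N$
and special covariances, and their constants depend on both. Dynamical
sensitivity \cite{BHPS} allows general properties, but for a particular
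one-parameter process. The closest dimension-free results are the
inequalities of Borell \cite{Bor85}, Isaksson and Mossel \cite{IM}, and
Neeman \cite{Nee}. For nonnegatively correlated vectors, they show that
half-spaces are the hardest sets of given measure to hit. These results see
only the measure of $A$, which does not determine the answer.

The necessity of our criterion follows by chaining. Sufficiency is the main
difficulty. The usual proofs for linear suprema rest on Slepian's lemma or
on Gaussian concentration. The former fails for general sets, and the latter
only brings the process close to the target. We combine two other tools. One
is a Sudakov inequality for arbitrary sets, proved by a martingale method in
the spirit of Eldan \cite{El}. It succeeds with high probability but uses
only one scale of $T$. The other is a second moment estimate, which uses
many scales but succeeds only with small probability. We apply them to
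independent copies of the process, so that the second tool builds a random
target for the first.

We do not obtain sharp constants, and we do not treat classes of sets other
than half-spaces. Some homogeneity assumption is unavoidable, since entropy
numbers do not characterize general Gaussian suprema \cite{Tal}.

\medskip
\noindent{\bf Notation and Overview.}
We write $\gamma$ for the standard Gaussian measure on $\R^N$. Densities and
$L^q$ norms are taken with respect to $\gamma$. The Ornstein--Uhlenbeck
semigroup is
\[
 P_\tau f(x)=\int f\big(e^{-\tau}x+\sqrt{1-e^{-2\tau}}\,z\big)\,d\gamma(z)~,
\]
and $P_\tau(x,\cdot)$ is its kernel. If $\inner st=e^{-\tau}$, then the law
of $X_t$ given $X_s=x$ is $P_\tau(x,\cdot)$. Balls $B(t,r)$ are closed, and
$\cov(T,r)$ is the least number of balls of radius $r$, centered in $T$,
that cover $T$.

Section \ref{sec:entropy} contains the main theorem and its proof. The
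comparison theorem is in Section \ref{sec:comparison}, and threshold
dimensions are treated in Section \ref{sec:dimension}. The Gaussian
estimates used along the way are proved in the Appendix.

\section{Metric entropy}
\label{sec:entropy}

The entropy numbers of $T$ are $e_0(T)=\diam(T)$ and
\[
 e_j(T)=\min\{r\ge0:\cov(T,r)\le2^{2^j}\}~,\qquad j\ge1~.
\]
Given $\lambda>0$ and $\tau_0,\ldots,\tau_m\ge0$, the \emph{chain} of $A$
with these parameters is defined by
\begin{equation}\label{eq:chain}
 A_{m+1}=A~,\qquad
 A_j=\{x:P_{\tau_j}\1_{A_{j+1}}(x)\ge\exp(-\lambda2^j)\}~,\quad 0\le j\le m~.
\end{equation}
Think of a point that is perturbed by noise in successive rounds. In round
$j$ we may condition the noise on any event of probability at least
$\exp(-\lambda2^j)$. Then $A_0$ is the set of starting points from which we
can be sure of ending in $A$. Taking $\tau_j=e_j(T)^2$, we define
\[
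 \hull_\lambda(T,A)=\sup_{m\ge0}\gamma(A_0)~.
\]
This is nondecreasing in $\lambda$. If $A$ is a half-space, then the $A_j$
are parallel half-spaces, and the conditioning in round $j$ gains a distance
of order $\sqrt\lambda\,2^{j/2}e_j(T)$. The sum of these distances is
Dudley's entropy sum.

We call $T$ \emph{$K$-homogeneous}, where $K\ge1$, if it carries a Borel
probability measure $\mu$ such that
\[
 \mu(B(s,r))\le\mu(B(t,Kr))\qquad\text{for all }s,t\in T\text{ and }r>0~.
\]
If the process is stationary, meaning that the isometries of $T$ act
transitively, then Haar measure gives $K=1$. Bi-Lipschitz images of such
sets, and Ahlfors regular sets, are $K$-homogeneous for some $K$.

\begin{theorem}\label{thm:entropy}
{\sc (metric entropy.)} For every $N$, every Borel set $A\subset\R^N$, and
every index set $T$, the following hold:
\begin{itemize}
\item[(i)] {\sc (necessary.)} If $\lambda\ge16$, then
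$\hit(T,A)\le\hull_\lambda(T,A)+4e^{-\lambda/8}$.
\item[(ii)] {\sc (sufficient.)} If $T$ is $K$-homogeneous, $\lambda\ge1$,
and $k\ge C_K\lambda$, then
\[
 \hit(T^{(k)},A)\ge\hull_\lambda(T,A)-e^{-\lambda}~.
\]
\end{itemize}
The constant $C_K$ depends only on $K$.
\end{theorem}

\subsubsection*{Proof of Theorem \ref{thm:entropy}, part (i).}

Part (i) is the case $S=T$, $L=v=1$ of the next statement.

\begin{proposition}\label{prop:upper}
Let $S,T$ be index sets and $L,v\ge1$. Suppose that $\diam(S)\le Le_0(T)$
and $\cov(S,Le_j(T))\le\exp(v2^j)$ for all $j\ge1$. If $\lambda\ge16L^2v$,
then
\[
 \hit(S,A)\le\hull_\lambda(T,A)+4e^{-\lambda/(8L^2)}~.
\]
\end{proposition}

\begin{proof}
Let $F\subset S$ be finite, and choose $m$ with $|F|\le\exp(v2^{m+1})$. Let
$S_0=\{t_0\}\subset S$ and $S_{m+1}=F$. For $1\le j\le m$, let $S_j$ be the
set of centers of a minimal cover of $S$ at radius $Le_j(T)$. Assign to each
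$t\in S_{j+1}$ a parent $t'\in S_j$ within distance $Le_j(T)$.

Suppose that $X_t\in A$ for some $t\in F$ but $X_{t_0}\notin A_0$. Following
parents, we find $j$ and $t\in S_{j+1}$ with $X_t\in A_{j+1}$ and
$X_{t'}\notin A_j$. This is impossible if $e_j(T)=0$. Otherwise, for fixed
$t$, it has probability at most $2\exp(-\lambda2^j/(4L^2))$ by Lemma
\ref{lem:noise}(b). It remains to note that
\[
 \sum_{j\ge0}2\exp\Big(v2^{j+1}-\frac{\lambda2^j}{4L^2}\Big)
 \le4e^{-\lambda/(8L^2)}~.\qedhere
\]
\end{proof}

\subsubsection*{Proof of Theorem \ref{thm:entropy}, part (ii).}

By monotonicity in $\lambda$ we may assume $\lambda\ge2$. The statement is
trivial when $T$ is a single point. Write $e_j=e_j(T)$, fix $m$, and let
$(A_j)$ be the chain with $\tau_j=e_j^2$. Rounds with $e_j=0$ do nothing, so
we may assume $e_m>0$. We show that
$\hit(T^{(k)},A)\ge\gamma(A_0)-e^{-\lambda}$.

The rounds will be grouped in blocks of length $\ell$, indexed by
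$0\le a\le\bar a=\lfloor m/\ell\rfloor$. The number $R=2^\ell\ge4$ will be
chosen in terms of $K$. After that, $k/\lambda$ is taken sufficiently large.

\medskip
\noindent{\em The index set.}
Let $k_0=\lfloor k/(3200K^2)\rfloor\ge1$ and $\beta=\sqrt{2k_0/k}$, so that
$1/80\le K\beta\le1/40$. Put
\[
 V=\{(\beta t,\sqrt{1-\beta^2}):t\in T^{(k_0)}\}~,\qquad
 Y_{s,t}=\frac{X_s+X'_t}{\sqrt2}\quad(s,t\in V)~,
\]
where $X$ and $X'$ are independent copies of the process indexed by $V$.
Comparing covariances shows that $Y$ has the law of the process indexed by
the part of $T^{(k)}$ in which the last $k-2k_0$ components are held fixed.
It therefore suffices to hit $A$ with $Y$.

Let $\mu_V$ be the image of $\mu^{\otimes k_0}$ on $V$. Homogeneity is a
stochastic domination between the distances from two fixed points to a
random point. Such domination is preserved by independent sums of squares,
so $V$ is $K$-homogeneous with measure $\mu_V$.

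Let $r_a=K\beta e_{\ell a}$ and $K_1=30K^2$. Then $\diam(V)\le r_0\le1/20$.
We claim that, for all $t\in V$,
\begin{equation}\label{eq:balls}
 \mu_V(B(t,r_a))\ge\exp(-k_0R^a)~,\qquad
 \mu_V(B(t,r_a/K_1))\le\exp(-k_0R^a/2)~.
\end{equation}
Put $j=\ell a$. Some ball of radius $e_j$ in $T$ has measure at least
$2^{-2^j}$. Hence so does every ball of radius $Ke_j$, which gives the first
inequality. Next, $T$ contains at least $2^{2^j}$ points whose mutual
distances exceed $2e_j/3$. Thus some ball of radius $e_j/3$, and hence every
ball of radius $e_j/(3K)$, has measure at most $2^{-2^j}$. For a point of
$B(t,r_a/K_1)$, at most $k_0/100$ components are farther than $e_j/(3K)$
from the corresponding components of $t$. The measure of this ball is
therefore at most
\[
 (100e)^{k_0/100}\,2^{-0.99k_02^j}\le\exp(-k_02^j/2)~.
\]

\medskip
\noindent{\em The chain.}
Apply Lemma \ref{lem:rescale} with $L=6400\ell$, and call the resulting
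chain $(A'_j)$. Put $U_a=A'_{\ell a}$ for $a\le\bar a$, and
$U_{\bar a+1}=A$. Let $\Lambda=16LR\lambda$ and $h_a=\Lambda R^a$. Then
\begin{equation}\label{eq:start}
 \gamma(U_0)\ge\gamma(A_0)-e^{-2\lambda}~.
\end{equation}
By the semigroup property there are times $\sigma_a\le r_a^2$ such that
$P_{\sigma_a}\1_{U_{a+1}}\ge e^{-h_a}$ on $U_a$. For $x\in U_a$, let
$Q_a(x,\cdot)$ be $P_{\sigma_a}(x,\cdot)$ conditioned on $U_{a+1}$. For
other $x$, let it be $P_{\sigma_a}(x,\cdot)$. Thus
$Q_a\le e^{h_a}P_{\sigma_a}$, and $Q_a$ sends measures on $U_a$ to measures
on $U_{a+1}$.

\medskip
\noindent{\em The stages.}
Call $a\le\bar a$ \emph{flat} if $a=0$ or $r_a\ge r_{a-1}/R$. The
\emph{successor} $b$ of a flat index $a$ is the next flat index, or
$\bar a+1$ if there is none. Then
\begin{equation}\label{eq:steep}
 r_i\le r_{i-1}/R\qquad\text{for }a<i<b~.
\end{equation}
Put $J=\lceil\log_2(K_1R)\rceil$ and $H_a=k_0R^a/(4J)$. The following
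proposition is the key step.

\begin{proposition}\label{prop:stage}
There are $c,C_1>0$, depending on $K$ but not on $R$, such that the
following holds if $k_0\ge4C_1R\Lambda+4$. Let $a$ be flat with successor
$b$, and let $(u,u')\in V^2$. Then there is a deterministic set
$F\subset V^2$ with $|F|\le4\exp(H_a+C_1h_b)$ such that
\[
 \PROB\big\{Y_{u,u'}\in U_a,\ Y_{s,t}\notin U_b\text{ for all }(s,t)\in F\big\}
 \le11\exp(-cH_a+C_1h_{a+1})~.
\]
\end{proposition}

We first finish the proof of the theorem. Choose $R\ge\max(4,4/c)$. Start
with any pair at index $0$, and give each pair at a flat index the set of
children supplied by Proposition \ref{prop:stage}. This produces a finite
deterministic tree. The number of its pairs at a flat index $a$ is at most
$4^a\exp(2H_a/R+2C_1h_a)$. Hence the probability that one of them suffers
the event of the proposition is at most
\[
 11\cdot4^a\exp\Big(-R^a\Big(\frac{ck_0}{8J}-3C_1R\Lambda\Big)\Big)
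 \le e^{-2\lambda R^a}~,
\]
once $k/\lambda$ is large enough in terms of $K$. If none of these events
occurs and the value of $Y$ at the root lies in $U_0$, then its value at
some leaf lies in $A$. By (\ref{eq:start}), this has probability at least
$\gamma(A_0)-3e^{-2\lambda}\ge\gamma(A_0)-e^{-\lambda}$. \qed

\begin{proof}[Proof of Proposition \ref{prop:stage}]
We take $C_1=129K_1^2$. The set $F$ will be a product $F_1\times F_2$.

\medskip
\noindent{\em Directions for the first copy.}
For $s,s'\in V$, let $i(s,s')$ be the largest $i$ with $a<i<b$ and
$|s-s'|\le r_i/K_1$. Put $i(s,s')=a$ if there is no such $i$. Sample
$M_1=\lceil\exp(C_1h_b)\rceil$ independent points from $\mu_V$ conditioned
on $B(u,r_a)$. By (\ref{eq:balls}), two independent points have
$i(s,s')=i>a$ with probability at most $\exp(-k_0R^i/4)$. Our assumption on
$k_0$ gives $\sum_{i\ge1}\exp(C_1h_{i+1}-k_0R^i/4)\le1$. Taking
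expectations, we find a list $F_1$ of $M_1$ points of $B(u,r_a)$, possibly
with repetitions, such that
\begin{equation}\label{eq:sample}
 \frac1{M_1^2}\sum_{s,s'\in F_1}\exp\big(C_1h_{i(s,s')+1}\big)
 \le3\exp(C_1h_{a+1})~.
\end{equation}
Here the diagonal terms contribute at most $1$.

Define the random target
\[
 G=\{z\in\R^N:(X_s+z)/\sqrt2\in U_b\text{ for some }s\in F_1\}~.
\]
It depends only on $X$. Put $y=X'_{u'}$ and
$\varrho=e^{-\theta}=\sqrt{1-20r_a^2}$, so that $\theta\le20r_a^2$. For
$\delta\in(0,1)$, consider the event
\[
 E=\{Y_{u,u'}\in U_a,\ P_\theta\1_G(y)<\delta\}~.
\]
We claim that
\begin{equation}\label{eq:claim}
 \PROB\{E\}\le3\delta^{1/67}\exp(C_1h_{a+1})~.
\end{equation}
To prove this, assume $\PROB\{E\}>0$ and put $h=\log(2/\PROB\{E\})$. We use
the second moment method with weights tailored to $E$.

\medskip
\noindent{\em The weights.}
Let $\xi$ be an independent standard normal vector, and let
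$y'=\varrho y+\sqrt{1-\varrho^2}\,\xi$. For $s\in F_1$, define the standard
normal vectors
\[
 Z_s=\frac{X_s+y'}{\sqrt2}~,\qquad
 W_s=\frac{X_s+\varrho y}{\sqrt{1+\varrho^2}}~.
\]
Given $(X,y)$, the law of $Z_s$ is $P_{\theta'}(W_s,\cdot)$, where
$e^{-2\theta'}=1-10r_a^2$. In particular $\theta'\ge5r_a^2$. The correlation
of $W_s$ and $Y_{u,u'}$ is
\[
 e^{-\tau(s)}:=\frac{\inner su+\varrho}{\sqrt{2(1+\varrho^2)}}
 \ge1-\frac{(1-\varrho)^2}2-\frac{r_a^2}2\ge1-r_a^2~,
\]
because $(1-\varrho)^2\le400r_a^4\le r_a^2$. Thus $\tau(s)\le2r_a^2$.

Let $E_s=E\cap\{\PROB\{E\mid W_s\}\ge e^{-h}\}$. Then
$\PROB\{E_s\}\ge e^{-h}$. Let $g_s$ be the density of $W_s$ given $E_s$. If
$\PROB\{E\mid W_s=w\}\ge e^{-h}$, let $Q(w,\cdot)$ be the law of $Y_{u,u'}$
given $W_s=w$ and $E$. For other $w$, let it be $P_{\tau(s)}(w,\cdot)$. Then
$Q\le e^hP_{\tau(s)}$. Moreover, $(g_s\gamma)Q$ is the law of $Y_{u,u'}$
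given $E_s$. This law is carried by $U_a$ and has density at most $e^h$.

Let $f_s$ be the density of $(g_s\gamma)QQ_a\cdots Q_{b-1}$, chosen to
vanish outside $U_b$, and put
\[
 \Psi=\frac1{M_1}\sum_{s\in F_1}f_s(Z_s)~.
\]
If $\Psi>0$, then $y'\in G$. The definition of $E$ therefore gives
\begin{equation}\label{eq:positive}
 \PROB\{E,\ \Psi>0\}\le\delta~.
\end{equation}

\medskip
\noindent{\em The first moment.}
We apply Lemma \ref{lem:transport} to $g_s$ and the kernels
$Q,Q_a,\ldots,Q_{b-1}$. By (\ref{eq:steep}), their total time $\Sigma$ is at
most $4r_a^2$. We may therefore use the smoothing time
$(\theta'-\Sigma)/2\ge r_a^2/2$. Using (\ref{eq:steep}) again, we get
\[
 \Xi\le\frac8{r_a^2}\Big(2hr_a^2+\sum_{l\ge0}2^{l+1}h_aR^l\,r_a^2R^{-2l}\Big)
 \le16h+32h_a~.
\]
It follows that
\[
 \EXP[\1_Ef_s(Z_s)]\ge\PROB\{E_s\}\int g_s\,P_{\theta'}f_s\,d\gamma
 \ge\exp(-33h-64h_a)~.
\]
The same lower bound holds for $\EXP[\1_E\Psi]$.

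\medskip
\noindent{\em The second moment.}
For $a<i<b$, put $\theta_i=r_i^2/(8K_1^2)$. The measure
$(g_s\gamma)QQ_a\cdots Q_{i-1}$ has density at most $\exp(h+h_i)$. Apply
Lemma \ref{lem:transport} to this density and the kernels
$Q_i,\ldots,Q_{b-1}$, with smoothing time $\theta_i$. By (\ref{eq:steep}),
$\Xi\le64K_1^2h_i$, so
\[
 \|P_{\theta_i}f_s\|_2^2\le\exp(h+C_1h_i)~.
\]
We also have $\|f_s\|_2^2\le\|f_s\|_\infty\le\exp(h+h_b)$.

Now take $s,s'\in F_1$ and put $i=i(s,s')+1$. The correlation of $Z_s$ and
$Z_{s'}$ is $e^{-\sigma}=1-|s-s'|^2/4$. If $i<b$, then $|s-s'|>r_i/K_1$, and
so $\sigma\ge2\theta_i$. If $i=b$, we use the bound on $\|f_s\|_2$. In both
cases,
\[
 \EXP[f_s(Z_s)f_{s'}(Z_{s'})]
 \le\|P_{\sigma/2}f_s\|_2\,\|P_{\sigma/2}f_{s'}\|_2\le\exp(h+C_1h_i)~.
\]
By (\ref{eq:sample}), $\EXP\Psi^2\le3\exp(h+C_1h_{a+1})$. The
Cauchy--Schwarz inequality and (\ref{eq:positive}) now give
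\[
 \delta\ge\frac{(\EXP[\1_E\Psi])^2}{\EXP\Psi^2}
 \ge\frac13\exp\big(-67h-(128+C_1)h_{a+1}\big)~.
\]
Since $\PROB\{E\}=2e^{-h}$, this proves (\ref{eq:claim}).

\medskip
\noindent{\em Directions for the second copy.}
Let $\bar\mu(r)=\sup_t\mu_V(B(t,r))$. As $a$ is flat, (\ref{eq:balls}) gives
$\bar\mu(Rr_a)\ge\exp(-k_0R^{a-1})$. For $a=0$ this holds because the left
side is $1$. Hence
\[
 \bar\mu(Rr_a)/\bar\mu(r_a/K_1)\ge\exp(k_0R^a/4)~.
\]
At most $J$ doublings separate these two radii. So there is
$\rho\ge r_a/K_1$ with $\bar\mu(2\rho)\ge e^{H_a}\bar\mu(\rho)$. By
homogeneity, $\mu_V(B(u',2K\rho))\ge\bar\mu(2\rho)$. This ball therefore
contains a set $F_2$ of $\lceil e^{H_a}\rceil$ points whose mutual distances
exceed $\rho$.

Condition on $X$, which fixes $G$ and leaves the law of $X'$ unchanged.
Lemma \ref{lem:step}, with $r=\rho$ and $L=20K_1^2$, shows that
\[
 \PROB\{P_\theta\1_G(y)\ge\delta,\ X'_t\notin G\text{ for all }t\in F_2\}
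 \le8e^{-c_1H_a}/\delta~,
\]
where $c_1>0$ depends only on $K$. If $X'_t\in G$, then $Y_{s,t}\in U_b$ for
some $s\in F_1$. Take $\delta=e^{-c_1H_a/2}$ and add (\ref{eq:claim}). This
proves the proposition with $c=c_1/134$.
\end{proof}

\section{Comparison}
\label{sec:comparison}

Slepian's lemma says that a process with larger increments is more likely to
reach a half-space. This is false for general targets. For instance, two
antipodal unit vectors hit a symmetric set no more often than one of them
alone. The next theorem restores the principle for all targets, and requires
only a comparison of entropies.

\begin{theorem}\label{thm:comparison}
{\sc (comparison.)} Let $T$ be a $K$-homogeneous index set and let $L\ge1$.
Let $S$ be any index set such that $\cov(S,Lr)\le\cov(T,r)^L$ for all $r>0$.
There is a constant $C=C(K,L)$ such that, for all $k\ge C$, all $N$, and all
Borel sets $A\subset\R^N$,
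\[
 \hit(S,A)\le\hit(T^{(k)},A)+e^{-k/C}~.
\]
\end{theorem}

\begin{proof}
The hypothesis gives $\diam(S)\le2Le_0(T)$ and
$\cov(S,Le_j(T))\le\exp(L2^j)$ for $j\ge1$. If $e_j(T)=0$, this follows by
letting $r\downarrow0$. Apply Proposition \ref{prop:upper} with $(2L,L)$ in
place of $(L,v)$ and with $\lambda=k/C_K$. Then apply Theorem
\ref{thm:entropy}(ii).
\end{proof}

Taking $A=\{\phi>x\}$ compares the distributions of $\sup_s\phi(X_s)$ and
$\sup_t\phi(X_t)$ for an arbitrary measurable function $\phi$. If $S$ and
$T$ are both homogeneous and have comparable entropies, the comparison holds
in both directions. This is a dimension-free counterpart, up to constant
factors in the entropy, of the intersection equivalence that Peres
\cite{Per} found between Brownian paths and branching processes.

\section{Threshold dimension}
\label{sec:dimension}

We now return to the model of \cite{AB}. The entropy numbers of the circle
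are $e_0(S^1)=2$ and $e_j(S^1)=2\sin(\pi2^{-2^j-1})\ge2\cdot2^{-2^j}$ for
$j\ge1$. For $\gamma(A)>0$, put
\[
 \kappa(A)=\inf\{\lambda\ge1:\hull_\lambda(S^1,A)\ge1/2\}~.
\]
By the \emph{VC dimension} of an index set $S\subset S^{d-1}$ we mean that
of the class of half-spaces $\{x:\inner xs\ge0\}$, $s\in S$. For the whole
sphere it equals $d$.

\begin{theorem}\label{thm:dimension}
{\sc (threshold dimension.)} There is a universal constant $C$ such that the
following hold for every $N$ and every Borel set $A\subset\R^N$ of positive
measure:
\begin{itemize}
\item[(i)] {\sc (necessary.)} If $S$ has VC dimension at most $v$, where
$1\le v\le\kappa(A)/C$, then $\hit(S,A)\le e^{-\kappa(A)/C}$.
\item[(ii)] {\sc (sufficient.)} If $d\ge C\kappa(A)$, then
$\hit(S^{d-1},A)\ge1-e^{-d/C}$.
\end{itemize}
\end{theorem}

\begin{proof}
We first show that, for $\lambda\ge1$,
\begin{equation}\label{eq:zeroone}
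 \hull_\lambda(S^1,A)>e^{-\lambda}\quad\Longrightarrow\quad
 \hull_{4\lambda}(S^1,A)\ge1-e^{-\lambda}~.
\end{equation}
Choose a chain with $\gamma(A_0)\ge e^{-\lambda}$. Then
$\gamma(A_1)=\int P_4\1_{A_1}d\gamma\ge e^{-2\lambda}$. Let
$D=\{P_4\1_{A_1}<e^{-4\lambda}\}$. By the reverse hypercontractive
inequality (\ref{eq:reverse}), $\gamma(D)\gamma(A_1)\le e^{-3\lambda}$, so
$\gamma(D)\le e^{-\lambda}$. The chain with parameter $4\lambda$ starts from
a set containing $D^c$, which proves (\ref{eq:zeroone}).

For part (i), take $\lambda=\kappa(A)/8$, which is at least $48v$ if $C$ is
large. By (\ref{eq:zeroone}) and the definition of $\kappa(A)$, we have
$\hull_\lambda(S^1,A)\le e^{-\lambda}$. The half-spaces with normals $s$ and
$t$ differ on a set of Gaussian measure at least $|s-t|/\pi$. By Haussler's
theorem \cite{Hau}, a class of VC dimension $v$ has at most
$e(v+1)(2e/\epsilon)^v$ members at mutual $L^1$ distances at least
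$\epsilon$. Thus $\cov(S,e_j(S^1))\le\exp(3v2^j)$ for $j\ge1$. Proposition
\ref{prop:upper} gives $\hit(S,A)\le e^{-\lambda}+4e^{-\lambda/8}$.

For part (ii), let $k=\lfloor d/2\rfloor$, so that $(S^1)^{(k)}$ embeds in
$S^{d-1}$. Put $\lambda=k/(4C_K)$ with $K=1$. If $C$ is large, then
$\lambda>\kappa(A)$. By (\ref{eq:zeroone}) and Theorem
\ref{thm:entropy}(ii), $\hit(S^{d-1},A)\ge1-2e^{-\lambda}$.
\end{proof}

Thus, for every graph property and every $p$, the threshold dimension of
\cite{AB} is of order $\kappa(A)$.

A single round of the chain and (\ref{eq:reverse}) show that
$\kappa(A)\le C\log(e/\gamma(A))$. For directions restricted to the cube
$\{\pm1\}^d/\sqrt d$, the threshold dimension is of exactly this order. The
lower bound is the union bound, and the upper bound follows from Lemma
\ref{lem:sudakov}, since the cube has $e^{d/8}$ points at mutual distances
at least $1$. For the sphere, the later rounds can matter a great deal. If
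$A$ is a ball around the origin of $\R^N$, then $\hit(S^N,A)=1$. Hence
$\kappa(A)\le C(N+1)$, however small $\gamma(A)$ is.

\section{Appendix}

We use two classical inequalities. Let $\xi,\xi'$ be standard normal vectors
with correlation $\varrho\in[0,1)$. Nelson's hypercontractive inequality
\cite{Nel} states that $\|\EXP[\phi(\xi')\mid\xi]\|_s\le\|\phi\|_q$ whenever
$q,s>1$ and $\varrho^2\le(q-1)/(s-1)$. Borell's reverse inequality
\cite{Bor82} implies that, for Borel sets $D,U$ and $\tau>0$,
\begin{equation}\label{eq:reverse}
 \int_DP_\tau\1_U\,d\gamma\ge\big(\gamma(D)\gamma(U)\big)^{1/(1-e^{-\tau})}~.
\end{equation}

\subsection{Changing the amount of noise}

When $N$ is large, the kernels $P_\tau(x,\cdot)$ and $P_{2\tau}(x,\cdot)$
are almost mutually singular. The next lemma shows that they can
nevertheless be exchanged, outside a small set of starting points.

\begin{lemma}\label{lem:noise}
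Let $\tau>0$, $L\ge1$, and $\delta\in(0,1)$. Let $U$ be a Borel set and
$D=\{P_\tau\1_U<\delta\}$.
\begin{itemize}
\item[(a)] If $0\le\sigma\le L\tau$, then
$\int_DP_\sigma\1_U\,d\gamma\le2\delta^{1/(4L)}$.
\item[(b)] If $s,t$ are unit vectors with $|s-t|^2\le L\tau$, then
$\PROB\{X_s\in D,\ X_t\in U\}\le2\delta^{1/(4L)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $F(\sigma)=\int_DP_\sigma\1_U\,d\gamma$. First let $\sigma\le\tau$, and
put $D'=D\cap\{P_\sigma\1_U\ge\sqrt\delta\}$. Then
\[
 \delta\gamma(D')\ge\int_{D'}P_{\tau-\sigma}P_\sigma\1_U\,d\gamma
 \ge\sqrt\delta\,\|P_{(\tau-\sigma)/2}\1_{D'}\|_2^2
 \ge\sqrt\delta\,\gamma(D')^2~.
\]
Hence $\gamma(D')\le\sqrt\delta$ and $F(\sigma)\le2\sqrt\delta$.

By the Hermite expansion, $F$ extends holomorphically to the right
half-plane, where $|F|\le1$. For $\sigma>\tau$, the two-constants theorem
\cite[Section 4.3]{Ran} gives $F(\sigma)\le(2\sqrt\delta)^\omega$. Here
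$\omega$ is the harmonic measure of the slit $(0,\tau]$ in the slit
half-plane, seen from $\sigma$. The conformal map
$z\mapsto\sqrt{z^2-\tau^2}$ shows that
$\omega=(2/\pi)\arcsin(\tau/\sigma)\ge1/(2L)$. This proves (a).

If $|s-t|\le1$, then $\inner st=e^{-\sigma}$ with $\sigma\le|s-t|^2$, and
(b) follows from (a). Otherwise $\tau>1/L$, and (\ref{eq:reverse}) gives
$\min(\gamma(D),\gamma(U))\le\delta^{(1-e^{-\tau})/2}\le\delta^{1/(4L)}$.
\end{proof}

\begin{lemma}\label{lem:rescale}
Let $\lambda\ge2$ and $L\ge1$. Let $(A_j)$ be the chain of $A$ with
parameters $\lambda$ and $\tau_0,\ldots,\tau_m>0$. Let $(A'_j)$ be its chain
with parameters $16L\lambda$ and $\tau_0/L,\ldots,\tau_m/L$. Then
$\gamma(A_0\setminus A'_0)\le e^{-2\lambda}$.
\end{lemma}

\begin{proof}
Put $\Delta_j=\gamma(A_j\setminus A'_j)$, so that $\Delta_{m+1}=0$. We show
by backward induction that $\Delta_j\le\exp(-2\lambda2^j)$. With
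$h=\lambda2^j$, Lemma \ref{lem:noise}(a) gives
\[
 e^{-h}\Delta_j\le\int_{(A'_j)^c}P_{\tau_j}\1_{A_{j+1}}\,d\gamma
 \le\int_{(A'_j)^c}P_{\tau_j}\1_{A'_{j+1}}\,d\gamma+\Delta_{j+1}
 \le3e^{-4h}~.
\]
Since $h\ge2$, it follows that $\Delta_j\le e^{-2h}$.
\end{proof}

\subsection{Separated directions}

The following Sudakov inequality holds for arbitrary targets and places no
sign condition on the correlations.

\begin{lemma}\label{lem:sudakov}
Let $r>0$ and $L\ge1$. Let $w_1,\ldots,w_M\in\R^d$ satisfy $|w_i|\le r$ and
$|w_i-w_j|\ge r/L$ for $i\ne j$. Let $\Gamma$ be an $N\times d$ standard
Gaussian matrix, and suppose that $\PROB\{\Gamma w_i\in U_i\}\ge\eta>0$ for
every $i$. Then
\[
 \PROB\{\Gamma w_i\notin U_i\text{ for all }i\}\le2M^{-1/(64L^2)}/\eta~.
\]
\end{lemma}

\begin{proof}
We may assume that no $w_i$ is zero, since otherwise the probability
vanishes. Put $q=64L^2$ and $\hat w_i=w_i/|w_i|$. Realize $\Gamma$ as the
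value at time $1$ of a matrix Brownian motion $(\Gamma_t)$. The martingales
$f_i(t)=\PROB\{\Gamma w_i\in U_i\mid\Gamma_t\}$ are continuous and take
values in $[0,1]$. They satisfy $df_i=\inner{a_i}{d\Gamma_t\hat w_i}$ for
adapted vectors $a_i\in\R^N$. Let
\[
 Z=\sum_if_i^q~,\qquad I=\sum_if_i^{q-2}|a_i|^2~.
\]
By It\^o's formula, $Z$ has drift $q(q-1)I/2$. Its quadratic variation grows
at rate
\[
 q^2\Big\|\sum_if_i^{q-1}a_i\otimes\hat w_i\Big\|_{\rm HS}^2
 \le q^2I\sup_{|z|=1}\sum_if_i^q\inner{\hat w_i}{z}^2~.
\]

Fix a unit vector $z$, and consider the indices for which $\hat w_i$ is
within distance $1/(4L)$ of the line $\R z$. The corresponding numbers
$\inner{w_i}{z}\in[-r,r]$ are $r/(2L)$-separated, so there are at most $5L$
of them. All other indices satisfy $\inner{\hat w_i}{z}^2\le1-1/(16L^2)$.
Since $f_i\le1$, as long as $Z\ge10L$ we have
\[
 \sum_if_i^q\inner{\hat w_i}{z}^2\le Z-\frac{Z-5L}{16L^2}\le(1-2/q)Z~.
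\]
During this time the drift of $Z^{-1/q}$ is at most
\[
 \frac{qI}2Z^{-1/q-1}\big[-(1-1/q)+(1+1/q)(1-2/q)\big]\le0~.
\]
Thus $Z^{-1/q}$, stopped when $Z\le10L$, is a bounded supermartingale. If
all the targets are missed, then $Z(1)=0$, so the stopping occurs. Its
probability is at most $(10L/Z(0))^{1/q}$. Finally, $Z(0)\ge M\eta^q$ and
$(10L)^{1/q}\le2$.
\end{proof}

\begin{lemma}\label{lem:step}
For every $L\ge1$ there is $c_1>0$ with the following property. Let $r>0$,
and let $u,t_1,\ldots,t_M$ be unit vectors with
$|t_i-u|\le\min(Lr,1/2)$ and $|t_i-t_j|>r$ for $i\ne j$. If
$0\le\theta\le Lr^2$, then for every Borel set $U$ and every $\delta\in(0,1)$,
\[
 \PROB\{P_\theta\1_U(X_u)\ge\delta,\ X_{t_i}\notin U\text{ for all }i\}
 \le8M^{-c_1}/\delta~.
\]
\end{lemma}

\begin{proof}
We may assume $M\ge2$. At most one point lies within $r/2$ of $u$, and we
discard it. The others satisfy $\tau_i:=-\log\inner{t_i}{u}\ge r^2/8$, so
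$\theta\le8L\tau_i$. Let $w_i=t_i-\inner{t_i}{u}u$. Then $|w_i|\le Lr$, and
\[
 |\inner{t_i-t_j}{u}|=\tfrac12\big||t_i-u|^2-|t_j-u|^2\big|
 \le\tfrac12|t_i-t_j|~.
\]
Consequently $|w_i-w_j|\ge r/2$.

Put $q=256L^2$, $\eta=M^{-1/(2q)}$, and $D_i=\{P_{\tau_i}\1_U<\eta\}$. By
Lemma \ref{lem:noise}(a),
\[
 \gamma\big(D_i\cap\{P_\theta\1_U\ge\delta\}\big)\le2\eta^{1/(32L)}/\delta~.
\]
By Markov's inequality, the points of $\{P_\theta\1_U\ge\delta\}$ that lie
in at least half of the $D_i$ have measure at most
$4\eta^{1/(32L)}/\delta$. Every other point $x$ of this set lies outside at
least $M/4$ of the $D_i$. Condition on $X_u=x$. Then $X_{t_i}$ has the form
$e^{-\tau_i}x+\Gamma w_i$, with $\Gamma$ a standard Gaussian matrix. Lemma
\ref{lem:sudakov}, with $2L$ in place of $L$, bounds the conditional
probability of missing $U$ by $2(M/4)^{-1/q}/\eta\le4\eta$. The lemma
follows with $c_1=1/(64Lq)$.
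\end{proof}

\subsection{Small perturbations}

The last lemma shows that conditioning a small noise, even on a very
unlikely event, has little effect once a larger noise is added.

\begin{lemma}\label{lem:transport}
Let $Q_0,\ldots,Q_l$ be Markov kernels on $\R^N$ such that
$Q_i(x,\cdot)\le e^{h_i}P_{\tau_i}(x,\cdot)$. Let $g$ be a bounded
probability density, and let $f$ be the density of
$(g\gamma)Q_0\cdots Q_l$. For a smoothing time $\theta>0$, put
\[
 \Sigma=\sum_i\tau_i~,\qquad\Xi=\frac4\theta\sum_i2^ih_i\tau_i~.
\]
Then
\[
 \|P_\theta f\|_2^2\le e^{2\Xi}\|g\|_\infty
 \qquad\text{and}\qquad
 \int g\,P_{2\theta+\Sigma}f\,d\gamma\ge e^{-2\Xi}~.
\]
\end{lemma}

\begin{proof}
A kernel with $\tau_i=0$ is the identity and can be skipped. For the others,
let $q_i=2^{2^{-i-1}}$ and $s_i=1+(q_i-1)\theta/\tau_i$. Then
$\prod_iq_i\le2$ and $1/s_i\le2^{i+2}\tau_i/\theta$.

Let $\theta'\ge\theta$. For an Ornstein--Uhlenbeck process started at a
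fixed point, the positions at times $\tau_i$ and $\tau_i+\theta'$ have
squared correlation
\[
 \frac{e^{2\tau_i}-1}{e^{2(\tau_i+\theta')}-1}\le\frac{\tau_i}\theta
 =\frac{q_i-1}{s_i-1}~.
\]
Jensen's inequality and hypercontractivity therefore give, pointwise and for
all $\phi\ge0$,
\[
 Q_iP_{\theta'}\phi
 \le e^{h_i/s_i}\big(P_{\tau_i}(P_{\theta'}\phi)^{s_i}\big)^{1/s_i}
 \le e^{h_i/s_i}\big(P_{\theta'+\tau_i}\phi^{q_i}\big)^{1/q_i}~.
\]
Apply this for $i=l,\ldots,0$, each time using Jensen's inequality to move
the power $1/q_i$ outside the remaining kernels. The result is
$Q_0\cdots Q_lP_\theta\phi\le e^\Xi(P_{\theta+\Sigma}\phi^2)^{1/2}$.
Integrating against $g\gamma$, we obtain
\[
 \int\phi\,P_\theta f\,d\gamma
 \le e^\Xi\Big(\int\phi^2\,P_{\theta+\Sigma}g\,d\gamma\Big)^{1/2}~.
\]
The first assertion follows by duality. For the second, take
$\phi=(P_{\theta+\Sigma}g)^{-1/2}$, so that the right side equals $e^\Xi$.
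Jensen's inequality for the probability density $P_\theta f$ gives
\[
 \int g\,P_{2\theta+\Sigma}f\,d\gamma=\int\phi^{-2}P_\theta f\,d\gamma
 \ge\Big(\int\phi\,P_\theta f\,d\gamma\Big)^{-2}\ge e^{-2\Xi}~.\qedhere
\]
\end{proof}

\end{document}
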